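# Non-laminar steady states of plane Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady three-dimensional viscous flow between two plates sliding in opposite directions, with no-slip conditions and no body force. For arbitrary horizontal periods and every sufficiently large Reynolds number, we construct at least $c\,\mathrm{Re}^{3/2}$ solutions other than the laminar one. Hence plane Couette flow, although linearly stable, is neither unique nor globally stable. Non-laminar steady states have been known numerically since 1990. The present proof uses no computer. It perturbs a plane-parallel flow that has a thin interior viscous layer.

## 1. Introduction

Fix $L_1,L_3>0$ and let $\Omega=(\mathbb R/L_1\mathbb Z)\times(-1,1)\times(\mathbb R/L_3\mathbb Z)$, with coordinates $(x,y,z)$. Steady flow driven by the two walls of $\Omega$ solves the Navier–Stokes equations

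$$
u\cdot\nabla u+\nabla p=\mathrm{Re}^{-1}\Delta u,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=\pm e_1\ \text{ on }y=\pm1. \tag{1.1}
$$

The velocity $u$ and the pressure $p$ are both periodic in $x$ and $z$. For every Reynolds number $\mathrm{Re}$, one solution is the laminar Couette flow $ye_1$.

A basic question in hydrodynamic stability is whether the walls can sustain any other motion. For small $\mathrm{Re}$ the energy method shows that they cannot [12]. Romanov [17] proved that Couette flow is linearly stable for all $\mathrm{Re}$, so no solution bifurcates from it. Its basin of attraction has been estimated by Bedrossian, Germain and Masmoudi [1] without walls, and by Chen, Wei and Zhang [3] in the channel. For the Euler equations, nearby non-parallel steady states exist [15].

Non-laminar solutions of (1.1) were found numerically by Nagata [16] and by Clever and Busse [4]. They now have a central place in the theory of transition [7, 18, 19]. Waleffe [18] explained them by a feedback between streamwise rolls, streaks and waves. Hall and Smith [10] and Hall and Sherwin [9] described this feedback by formal asymptotics. The wave amplitude and the critical-layer stress used below come from their theory. Its limit equations are nonlinear and have been solved numerically. States localized far from the walls were computed in [2, 6]. To our knowledge, no non-laminar solution of (1.1) has been proved to exist. We give such a proof here.

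Our starting point is the structure exploited by Gie, Kelliher, Lopes Filho, Mazzucato and Nussenzveig Lopes [8] for the vanishing viscosity limit. In a plane-parallel flow, the transverse velocity solves a linear drift–diffusion equation. Its viscous layer can therefore be isolated, and bounded in $L^1$-type norms uniformly in the viscosity. We apply this idea to an interior layer, with the $L^1$ estimate made on the Fourier side. We then show that a small departure from the symmetry can supply the force that maintains the flow.

Several other ingredients have known sources. We use Kelvin's solution of the linearized equations [13]. Weak defects in a uniform shear are known to support long waves [14], and our dispersion identity is a version of the long-wave relation in [11]. The driving of rolls by a uniform wave train resembles Craik's mechanism [5]. Coordinates adapted to a streak are used in [1, 3]. The new point is a regime, with a single long oblique wave over weak short rolls, in which the whole feedback can be computed explicitly.

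In Section 2 we state the theorem and describe the flows. Section 3 treats the waves. In Section 4 we construct a steady state in an unbounded shear, and in Section 5 we add the walls. Two appendices contain the linear and bilinear estimates.

**Notation 1.1.** There are two small parameters, $\varepsilon$ and $\delta$. Constants in $\lesssim$ and $O(\cdot)$ are independent of both. Constants in $\lesssim_\varepsilon$ and $O_\varepsilon(\cdot)$ may depend on $\varepsilon$. A quantity is $o(1)$ if it tends to zero when first $\delta\to0$ and then $\varepsilon\to0$.

**Notation 1.2.** A field is *odd* if it changes sign when all its variables do. For $f(y,z)$, $f_0$ is the average in $z$ and $\tilde f=f-f_0$. The Dirac mass at $y=0$ is $\delta_0$.

## 2. Waves, rolls and streaks: an overview

**Theorem 2.1.** *For all $L_1,L_3>0$ there are $c,C,\mathrm{Re}_0>0$ with the following property. If $\mathrm{Re}\ge\mathrm{Re}_0$, then (1.1) has at least $c\,\mathrm{Re}^{3/2}$ smooth solutions, no two of which are translates of each other, such that*

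$$c\,\mathrm{Re}^{-1/2}\le\|\nabla(u-ye_1)\|_{L^2(\Omega)}^2\le C\,\mathrm{Re}^{-1/2}.$$

By the energy identity, the mean wall shear is $1+|\Omega|^{-1}\|\nabla(u-ye_1)\|^2_{L^2}$. These flows thus have more drag than the laminar one. We do not estimate $\mathrm{Re}_0$, and we do not claim that our solutions lie on Nagata's branch.

We first remove the walls. Put $\theta=\varepsilon(x+z)$ and consider functions of $(\theta,y,z)\in\mathbb T\times\mathbb R\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Write

$$Z=\partial_z+\varepsilon\partial_\theta,\quad \nabla=(\partial_\theta,\partial_y,Z),\quad \nabla^\varepsilon=(\varepsilon^2\partial_\theta,\partial_y,Z),\quad \Delta=\nabla\cdot\nabla^\varepsilon,\quad \nu=\delta^3 .$$

The velocity $(y+u_1,\varepsilon u_2,\varepsilon u_3)$, with pressure $\varepsilon^2p$, is a steady flow of viscosity $\varepsilon\nu$ exactly when

$$
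(y\partial_\theta-\nu\Delta)u+u_2e_1+\nabla^\varepsilon p+u\cdot\nabla u=0,\qquad\nabla\cdot u=0. \tag{2.1}
$$

Our solution of (2.1) has three parts. The following description is only a guide to the proof.

**(W) The wave.** To leading order, the shear and the wave form a plane-parallel flow $(y,0,u_3(\theta,y))$, driven by a spanwise pressure gradient that is sinusoidal in $\theta$. It has a layer of width $\delta$ at $y=0$, which carries a stress $\tau(z)\delta_0\,e_3\otimes e_3$.

**(R) The rolls.** Variations of $\tau$ drive a $\theta$-independent flow in the $(y,z)$-plane.

**(S) The streak.** The rolls distort the shear. The distortion modulates $\tau$, and it also allows the wave to persist without forcing.

The modulation of $\tau$ reproduces itself for one wave amplitude. The wave needs no forcing for one streak amplitude, of order $\varepsilon^{1/2}$. Both are computed from

$$\Phi(y)=(1+|y|)e^{-|y|},\qquad Q(y)=(3+3|y|+y^2)e^{-|y|},\qquad T=4\pi\int_0^\infty e^{-2t^3/3}\,dt .$$

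## 3. Waves on a weak streak

### 3.1. Function spaces and the plane-parallel wave

We write $f=\sum_{l,n}e^{i(l\theta+nz)}\int\hat f_{ln}(s)e^{-isy}ds$, so that $y\partial_\theta$ becomes $l\partial_s$. Set

$$\gamma=n+\varepsilon l,\qquad k^2=\varepsilon^2l^2+\gamma^2\approx n^2+\varepsilon^2l^2,\qquad K^2=k^2+s^2,\qquad\kappa=1+k.$$

The $\theta$-average is denoted by $\langle\cdot\rangle$. A *wave* is an odd complex vector field with zero $\theta$-average. It is determined by its modes with $l\ge1$, and it is real when their coefficients are imaginary. For $l\ge1$ let

$$\varrho=l^{1/3}/\delta,\qquad s_*=\min(\max(-s,0),\varrho),\qquad m=(\kappa+s_*)^{5/4}.$$

The weight $m$ is nonincreasing in $s$. For a wave $f$, define

$$\|f\|_Y=\sum_{l\ge1,\,n}\int mF\,ds,\qquad F=\frac l\kappa|\hat f_1|+|\hat f_2|+|\hat f_3| .$$

An element of $X$ is a divergence-free wave $v$ together with an even pressure $p$ of zero $\theta$-average. We set

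$$\|v\|_X=\|y\partial_\theta v\|_Y+\nu\|\Delta v\|_Y+\|v_2e_1\|_Y+\|\nabla^\varepsilon p\|_Y,\qquad Lv=(y\partial_\theta-\nu\Delta)v+v_2e_1+\nabla^\varepsilon p .$$

Then, for $j=0,1,2$,

$$
\sum_{l,n}\sup_s\,lm\Big(\frac l\kappa|\hat v_1|+|\hat v_2|+|\hat v_3|\Big)\le\|v\|_X,\qquad
\|l^{(2-j)/3}(1+K)^jv\|_Y\lesssim\delta^{-1-j}\|v\|_X. \tag{3.1}
$$

The first bound follows by integrating $\partial_s\hat v$ from $-\infty$. For the second, split the integral at $|s|=\varrho$ when $j=0$, and interpolate.

The stress carried by the layer is measured by the bilinear form $\tau(v,v')(z)=\delta\int\langle v_3v_3'\rangle\,dy$. By (3.1), its Fourier coefficients satisfy

$$
\sum_n(1+|n|)^{5/4}|\tau_n(v,v')|\lesssim\|v\|_X\|v'\|_X. \tag{3.2}
$$

For functions of $(y,z)$ we use the norms

$$|a|_{\mathcal A}=\sum_n\int(1+K)^{5/4}|\hat a_n|\,ds,\qquad [a]_j=\sum_n\|(1+K)^j\hat a_n\|_{L^2}.$$

We write $[a]_j^*$ for the second sum with the extra weight $(1+|n|)^{3/4}$. The norms $|\cdot|_{\mathcal A}$, $[\cdot]_1$, $[\cdot]_2$ are algebra norms. Moreover $|a|_{\mathcal A}\lesssim[a]_2$, and $[aa']_j\lesssim[a]_1[a']_j$ for $j=-1,0,1$.

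Shifting $(n,s)$ by $(n',s')$ changes $m$ and $m/\kappa$ by at most the factor

$$
C\big(1+|s'|+|n'|/(1+\varepsilon l)\big)^{5/4}. \tag{3.3}
$$

Hence $\mathcal A$ acts boundedly on $Y$.

Define $B_Uv=-U\partial_\theta v-(v\cdot\nabla U)e_1$. If $U(0,z)=0$, then $U=yg$ with $g=\int_0^1U_y(ty,z)\,dt$, and $|g|_{\mathcal A}\le|U_y|_{\mathcal A}$. Writing $v_3U_z=Z(gyv_3)-gZ(yv_3)$, we obtain

$$
\|B_Uv\|_Y\lesssim|U_y|_{\mathcal A}\|v\|_X\qquad\text{if }U(0,\cdot)=0. \tag{3.4}
$$

A mode is *long* if $k<1/2$. Then $n=0$ and $k=\sqrt2\,\varepsilon l$. For each of these finitely many $l$, let $b^l$ be the odd function whose only coefficient with positive $\theta$-frequency is $\hat b_{l0}=-(3\pi)^{-1}\mathbf 1_{[-2,-1]}$. Thus $2\pi\int s\hat b\,ds=1$. Put $E_l(s)=\mathbf 1_{s>0}\,e^{-\nu s^3/(3l)}$.

**Lemma 3.1.** *The operator $L$ is injective on $X$.*

*(a) There are a linear map $R:Y\to X$, acting mode by mode, and functionals $\ell_l$, all with norm $O_\varepsilon(1)$, such that*

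$$LRf=f-\sum_{\rm long}\ell_l(f)\,b^le_1,\qquad \|Rf\|_X\lesssim\|f\|_Y+\varepsilon^{-1/4}\sum_{\rm long}\|F\|_{L^4(-1,1)}.$$

*(b) For each long mode, the equation $L\phi^l=-4k\varepsilon\, b^le_1$ has a solution, with pressure $p^l$, and*

$$\|\phi^l\|_X\lesssim1,\qquad\|y\partial_\theta\phi^l_1e_1\|_Y+\|\phi_2^le_1\|_Y\lesssim k.$$

*For fixed $l$, the transform of $q^l=Zp^l$ is an approximate identity in $L^1((1+|s|)^{5/4}ds)$, and*

$$\int m\,(\delta+\nu K^2)\,|l\hat\phi^l_3+E_l|\,ds=o(1).$$

The proof is in Appendix A. The real field $i\phi^1$ is the wave (W). By (b), $\tau(i\phi^1,i\phi^1)$ is a constant, equal to $T+o(1)$.

### 3.2. Stress and dispersion relation

When we work with a single harmonic, we omit the factor $e^{il\theta}$.

**Lemma 3.2.** *Fix $l,n\ge1$. Let $U=y\Phi(ny)\cos nz$ and $v=RB_U\phi^l$, with pressure $p$. Then $Zp=Q(ny)\cos nz+o(1)$, with the error measured in $L^1(m\,ds)$. If $l=1$, then*

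$$2\tau(i\phi^1,iv)=\big(\tfrac{13}3T+o(1)\big)\cos nz .$$

*Proof.* Consider $U=yg$ with $g=\Phi(ny)e^{inz}$ and $n$ of either sign. Then $\hat g=2|n|^3/(\pi(n^2+s^2)^2)$.

The terms of $B_U\phi^l$ that contain $\phi^l_1$ or $\phi_2^l$ are $O(k)$ in $Y$. For $U\partial_\theta\phi_2^l$ this uses $U\in\mathcal A$. The remaining terms equal $(n/l,0,1)f$, where $f=-gy\partial_\theta\phi_3^l$. The equation for $\phi_3^l$ gives

$$\hat f=\hat g*(\hat q^l+\nu K^2\hat\phi_3^l)=\hat g-\nu s^2E_l/l+o(1)\quad\text{in }L^1(m\,ds).$$

The second term is supported in $s>0$ and tends to zero locally uniformly. By (A.1), on bounded sets of $s$ the limiting equations are

$$l\partial_s(K^2\hat v_2)=2ns\hat g,\qquad iK^2\hat p=2n\hat g-2l\hat v_2,$$

the first being integrated from $-\infty$. Hence $l\hat v_2\to-n\hat g$ and $\widehat{Zp}\to4n^2\hat g/(n^2+s^2)$, which is the transform of $Q(ny)$. The latter convergence holds in $L^1(m\,ds)$, because $K\hat p$ is bounded in that space.

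Now let $l=1$. We have $(\partial_s+\nu K^2)\hat v_3=\hat f-\widehat{Zp}+o(1)$ and $\Phi(0)-Q(0)=-2$. By (A.2) and (A.3),

$$\delta\,\|\hat v_3+(2+\nu s^3/3)E_1\|_{L^1}=o(1).$$

The corresponding profile of $\hat\phi_3^1$ is $-E_1$. The mean of $t^3/3$ with respect to the weight $e^{-2t^3/3}$ on $(0,\infty)$ is $1/6$. Adding the modes $\pm n$ therefore gives the coefficient $2(2+\frac16)T$. ∎

A *streak* is a function $U(y,z)$ that is odd in $y$ and even in $z$. We measure it by $\|U\|=[\nabla U]_2+\|U_0'\|_{L^1}$.

**Proposition 3.3.** *Let $U$ be a streak with $\|\tilde U\|\lesssim\varepsilon^{1/2}$ and $\|U_0\|\lesssim\varepsilon$. Then $\|RB_U\|_{X\to X}\lesssim\varepsilon^{1/4}$. For each long mode, $\psi^l=(I-RB_U)^{-1}\phi^l$ satisfies*

$$(L-B_U)\psi^l=d_l(U)\,b^le_1,$$

*and the following hold when $\delta$ is small depending on $\varepsilon$.*

*(a) The difference $\psi^l-\phi^l$ is $RB_{\tilde U}\phi^l+O(\varepsilon)$ on the modes $n\neq0$, and is $O(\varepsilon^{3/4})$ on the mode $n=0$.*

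*(b) $\varepsilon^{-2}d_l=-4\sqrt2\,l+O(1+l\varepsilon^{3/4})$.*

*(c) Suppose that, for a bounded parameter $\eta$,*

$$\tilde U=\varepsilon^{1/2}\eta\,y\Phi\cos z+O(\varepsilon),\qquad U_0=\varepsilon\eta^2S+O(\varepsilon^{3/2}),$$

*where $S(0)=0$ and $S'=-2y^2(1+|y|)e^{-2|y|}$. Then, for fixed $l$,*

$$\varepsilon^{-2}d_l=-4\sqrt2\,l+\tfrac92\eta^2+o(1).$$

*Proof.* Write $U=yg$. We need the $L^4$ norm in Lemma 3.1(a) for $f=B_Uv$. Every term except $U_0\partial_\theta v$ has a bounded transform, by the first estimate in (3.1). For $g_0\,y\partial_\theta v$ we use

$$\|\hat g_0\|_{L^4}\le\int_0^1t^{-3/4}dt\;\|\widehat{U_0'}\|_{L^4}\lesssim\|U_0\|.$$

Thus $\|RB_Uv\|_X\lesssim\varepsilon^{-1/4}\|U\|\|v\|_X$, and the factor $\varepsilon^{-1/4}$ is absent for output modes $n\ne0$. Since $\psi^l-\phi^l=RB_U\psi^l$, its modes $n\neq0$ are $O(\varepsilon^{1/2})$. The mode $n=0$ of $B_U\psi^l$ is then $O(\varepsilon)$, and (a) follows.

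To compute $d_l$, introduce

$$\mathcal I(f)=2\pi\int_{-\delta^{-1/2}}^0(1+\delta^{1/2}s)\,s\hat f_{l0}(s)\,ds,\qquad|\mathcal I(f)|\lesssim\int m|\hat f_{l0}|\,ds .$$

Let $G=1+g$ and $\psi=\psi^l$. Let $p$ be the pressure of $\psi$, and $q=Zp$. Divide the first equation for $\psi$ by $G^2$ and use $\nabla\cdot\psi=0$. Together with the third equation, this gives

$$-(y\partial_y-1)\frac{\psi_2}G-Z\frac{y\psi_3}G+\frac{i\varepsilon^2lp-\nu\Delta\psi_1}{G^2}=\frac{d_lb^l}{G^2},\qquad il\frac{y\psi_3}G=\frac{\nu\Delta\psi_3-q}{G^2}.$$

We apply $\mathcal I$. The transform of $(y\partial_y-1)f$ is $-s^{-1}\partial_s(s^2\hat f)$. An integration by parts therefore bounds the first term by $O_\varepsilon(\delta^{1/8})$.

The viscous terms obey the same bound. Frequencies $K\le4\delta^{-1/2}$ of $\psi$ contribute $O_\varepsilon(\delta)$, by (3.1). Higher frequencies contribute only through frequencies $K'\ge\delta^{-1/2}$ of $G^{-2}-1\in\mathcal A$, and then $|s|\le\delta^{1/8}K'^{5/4}$. Consequently

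$$
d_l\,\mathcal I(b^lG^{-2})=\varepsilon\,\mathcal I\big((q+i\varepsilon lp)G^{-2}\big)+O_\varepsilon(\delta^{1/8}). \tag{3.5}
$$

The $z$-average of $q+i\varepsilon lp$ is $2q_0$. Taking $U=0$ in (3.5) shows that $2\mathcal I(q^l)=-4k+O_\varepsilon(\delta^{1/8})$. By (a),

$$|\mathcal I(q_0-q^l)|\lesssim k\,\|s(\hat p_0-\hat p^l)\|_{L^1}\lesssim k\varepsilon^{3/4}.$$

The function $G^{-2}-1$ has average $O(\varepsilon)$ and fluctuation $O(\varepsilon^{1/2})$ in $\mathcal A$. It therefore contributes $O(\varepsilon)$ to each of the two values of $\mathcal I$ in (3.5). This proves (b).

In case (c), Lemma 3.2 shows that its contribution on the right is

$$\varepsilon\eta^2\big(-4\,\mathcal I(S/y)+3\,\mathcal I(\Phi^2)-\mathcal I(Q\Phi)\big)+\varepsilon\,o(1).$$

For these three even functions, $\mathcal I(f)\to\int f'(y)\,y^{-1}dy$. Since $\Phi'=-ye^{-|y|}$ and $Q'=-y\Phi$, we find

$$\mathcal I(S/y)\to\tfrac12\int S'y^{-2}dy=-\tfrac32,\qquad\mathcal I(\Phi^2)\to-3,\qquad\mathcal I(Q\Phi)\to-\tfrac{15}2 .$$

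The coefficient is $6-9+\frac{15}2=\frac92$. ∎

## 4. Steady states in an unbounded shear

### 4.1. Viscous ansatz and existence result

We call $u$ *localized* if $\nabla u\in L^2(\mathbb T\times\mathbb R\times\mathbb T)$.

**Theorem 4.1.** *If $\varepsilon$ is small and $\delta<\delta(\varepsilon)$, then (2.1) has a real, odd, bounded, localized solution. It contains the mode $(l,n)=(0,1)$ and a mode with $l=1$. The linearization of (2.1) at this solution has no nonzero odd localized solution.*

We prove this in Section 4.4. High harmonics have layers thinner than $\delta$, so even a small displacement of the layer must be built into the coordinates.

In this section the physical height is called $x_2$, and we set $x_2=y-\zeta(y,z)$. Fix a real even function $\chi$ with $\chi(0)=1$ and $\hat\chi\in C_c^\infty(-1,1)$. The displacement is tied to the unknown $U(y,z)$ by

$$\zeta=\sum_{0<|n|\le1/\delta}\xi_n\chi(ny)e^{inz},\qquad\xi=U(0,\cdot).$$

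Then $[\zeta]_3\lesssim\sum|n|^{5/2}|\xi_n|\lesssim\|U\|$, and $\zeta$ has frequencies $K\lesssim1/\delta$. Put

$$J=1-\zeta_y,\qquad Dv=\Big(\frac{v_1}J,\;v_2-\frac{\zeta_zv_3}J,\;\frac{v_3}J\Big).$$

The physical derivatives become $\nabla_\zeta=(\partial_\theta,J^{-1}\partial_y,Z+J^{-1}\zeta_z\partial_y)$. We define $\nabla_\zeta^\varepsilon$ and $\Delta_\zeta$ accordingly. One checks that $\nabla_\zeta\cdot Dv=J^{-1}\nabla\cdot v$ and $Dv\cdot\nabla_\zeta=J^{-1}v\cdot\nabla$. We seek

$$
u=Ue_1+\nu Dr+\nu\delta^{1/2}Dv,\qquad r=(0,V,W)(y,z),\quad V_y+W_z=0,\quad v\in X, \tag{4.1}
$$

with $U$ and $r$ odd. Let

$$\sigma=\delta\langle v\otimes v\rangle,\qquad\mathsf A=\begin{pmatrix}(1+\zeta_z^2)/J&\zeta_z\\ \zeta_z&J\end{pmatrix}.$$

With divergences taken in $(y,z)$, the $\theta$-average of (2.1) reads

$$
-\operatorname{div}\big(\mathsf A\nabla(Dr)_i\big)+J(\nabla_\zeta P)_i+\operatorname{div}\big(r(Dr)_i+(\sigma D^t)_{\cdot i}\big)=0,\quad i=2,3, \tag{4.2}
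$$

$$
-\operatorname{div}(\mathsf A\nabla U)+V+\operatorname{div}\big(r(U-\zeta)+\nu J^{-1}\sigma_{\cdot1}\big)=0 . \tag{4.3}
$$

The pressure terms are $P_y$ and $(JP)_z+(\zeta_zP)_y$, and $V_0=0$. The $z$-averages of these equations are therefore $y$-derivatives. We integrate them once, with zero constants.

The remaining part of (2.1) is

$$
\begin{aligned}Lv={}&B_{U-\zeta}v+(\nabla^\varepsilon-D^{-1}\nabla^\varepsilon_\zeta)p+\nu(D^{-1}\Delta_\zeta D-\Delta)v\\&-\nu J^{-1}D^{-1}\big[r\cdot\nabla(Dv)+v\cdot\nabla(Dr)+\delta^{1/2}(v\cdot\nabla(Dv))_{\ne}\big],\end{aligned} \tag{4.4}
$$

where $f_{\neq}=f-\langle f\rangle$.

### 4.2. Estimates of the mean flow

For $M=(U,r,P)$ with $P$ even, and for an even function $\tau(z)$, set

$$\|M\|=\|U\|+[\nabla r]_0+\|W_0'\|_{L^1}+[P]_0,\qquad\|\tau\|=\sum_{n\ne0}|n|^{1/2}|\tau_n| .$$

**Lemma 4.2.** *There is $c>0$ such that the following hold.*

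*(a) For $\|\tau\|\le c$ there is a streak $U[\tau]$, holomorphic in $\tilde\tau$ and independent of $\tau_0,\varepsilon,\delta$, with*

$$\tilde U[\tau]=\sum_{n\ne0}\frac{\tau_n}{16|n|}\,y\Phi(ny)e^{inz}+O(\|\tau\|^2),\qquad U_0[\tau]=O(\|\tau\|^2).$$

*If $\tilde\tau=16\eta\cos z$, then $U_0[\tau]=\eta^2S+O(|\eta|^3)$.*

*(b) Let $\|v\|_X\lesssim1$, and suppose that $\tau=\tau(v,v)$ satisfies $\|\tau\|\le c$ and $|\tau_0|\le4$. For small $\delta$, equations (4.2)–(4.3) have a unique small solution $M$. It is holomorphic in $v$, the linearization in $M$ is invertible, and*

$$
\|U-U[\tau]\|+[\zeta]_3\lesssim\delta^{1/2},\qquad[\nabla r]^*_j\lesssim\delta^{-1/2-j}\quad(j=0,1). \tag{4.5}
$$

*Proof. Step 1: a prescribed stress.* Regard $\sigma$ as given, with norm

$$\|\sigma\|=[\sigma_{33}]_{-1}+[\partial_z\sigma_{33}]_{-1}+[\sigma_{22}]_0+[\sigma_{23}]_0+\|\sigma_{23}\|_{L^1}+\nu\big([\sigma_{12}]_2+[\sigma_{13}]_2+\|\sigma_{12}\|_{L^1}\big).$$

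On the modes $n\ne0$, invert the flat Stokes operator in (4.2), from $[\cdot]_{-1}$ to $[\cdot]_1$. Then invert the Laplacian in (4.3), from $[\cdot]_1$ to $[\cdot]_3$. The averaged equations give $P_0$, $W_0'$ and $U_0'$ directly.

The result is a fixed-point equation. It is holomorphic and bounded, uniformly in $\delta$, for small $M$ and bounded $\sigma$. This follows from the product rules of Section 3.1 and four observations.

- The coefficients are analytic functions of $\nabla\zeta$, and $[\nabla\zeta]_2\lesssim\|M\|$.
- The component $\sigma_{33}$ occurs only under a $z$-derivative.
- The function $W_0$ is bounded, and $\|\nabla^2\zeta\|_{L^1}\lesssim\|M\|$. Apart from $W_0\nabla^2\zeta$ and the stress, every term in $W_0'$ and $U_0'$ contains two $L^2$ factors.
- The term $(V(U-\zeta))_0$ lies in $H^2$, because its derivative is $(\tilde r\cdot\nabla(\tilde U-\zeta))_0$.

For $\sigma=\tau_0\delta_0\,e_3\otimes e_3$, a solution is $M=0$. We linearize there, and let the stress vary by $\tilde\tau\delta_0\,e_3\otimes e_3$. Since $\zeta_y(0,z)=0$, the rolls solve the Stokes system with force $(\tau_0\zeta_{zz},-\tilde\tau_z)\delta_0$. Also $\Delta U=V$. Hence

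$$\Delta^3U_n=n^2\tau_n\delta_0'-\tau_0n^4\zeta_n(0)\,\delta_0 .$$

The first term produces $\tau_n\,y\Phi(ny)/(16|n|)$. The second contributes $3\tau_0\zeta_n(0)/(16|n|)$ to $\xi_n$, because $\int(n^2+s^2)^{-3}ds=3\pi/(8|n|^5)$.

The linearized fixed-point map depends on $M$ only through $\xi$. It acts on $\xi$ by a multiplier of modulus at most $3|\tau_0|/16\le3/4$. The implicit function theorem therefore applies, uniformly in $\delta$ and in $|\tau_0|\le4$.

*Step 2: a stress on the plane $y=0$.* If $\sigma=\tau\delta_0\,e_3\otimes e_3$, the system is invariant under $y\mapsto-y$, with $U$, $V$ and $\zeta$ changing sign. By uniqueness, $U$ is odd in $y$ and $\zeta=0$. This defines $U[\tau]$, and $U_0'=(V\tilde U)_0$. For $\tilde\tau=16\eta\cos z$, the leading terms are

$$\tilde U=\eta y\Phi\cos z,\qquad V=\Delta\tilde U=-4\eta ye^{-|y|}\cos z.$$

This proves (a).

*Step 3: the stress of a wave.* By (3.1), the $L^\infty$, $L^2$ and $L^1$ norms of $\hat v$ are $O(1)$, $O(\delta^{-1/2})$ and $O(\delta^{-1})$. The $L^1$ norms of $\partial_s\hat v$ and $\hat v_2$ are $O(1)$. All these bounds are summable over the modes, with the weights of $Y$. The Young and Cauchy–Schwarz inequalities give

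$$\sum_n(1+|n|)^{5/4}\big(\|\hat\sigma_{33,n}\|_\infty+\delta^{-1}\|\partial_s\hat\sigma_{33,n}\|_\infty\big)\lesssim1,\qquad[\sigma_{2i}]_0+\|\sigma_{2i}\|_{L^1}\lesssim\delta^{1/2},$$

$$[\sigma]_j+[\sigma_{22}]_j^*+[\sigma_{23}]_j^*+[\sigma_{33}]_j^*\lesssim\delta^{-1/2-j}\qquad(j=0,1,2).$$

Since $\|(1+|s|)^{-1}\min(1,\delta|s|)\|_{L^2}\lesssim\delta^{1/2}$, we get $\|\sigma-\tau\delta_0\,e_3\otimes e_3\|\lesssim\delta^{1/2}$. Steps 1 and 2 now give $M$ and the first bound in (4.5).

For the second bound, view (4.2) as a Stokes system with perturbed coefficients. Treat the stress and the quadratic terms as sources. The perturbations $a$ of the coefficients satisfy $[a]_1^*+\delta[a]_2^*\lesssim[\zeta]_3$, so the top-order terms are absorbed by a Neumann series. Taking $j=0$ and then $j=1$, we obtain

$$[\nabla r]_0^*+[P]_0^*\lesssim\delta^{-1/2},\qquad[\nabla r]_1^*+[P]_1^*\lesssim\delta^{-3/2}+\delta^{-1}\big(1+[\nabla r]_0^*\big).\qquad∎$$

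### 4.3. Estimates of the remainder

Let $A_*=(48/(13T))^{1/2}$. Since $48/13<4$, Lemma 4.2 applies on a ball $\|v-iA_*\phi^1\|_X<c_0$, with $c_0$ independent of $\varepsilon$ and $\delta$. On this ball we write (4.4) as

$$
Lv=B_{U[\tau(v,v)]}\,v+N(v). \tag{4.6}
$$

**Lemma 4.3.** *On this ball, $N$ is holomorphic and $\|N(v)\|_Y\lesssim_\varepsilon\delta^{1/4}$.*

*Proof.* We estimate the terms in turn. Holomorphy follows from the bound, since $N$ is holomorphic with values in distributions.

*The streak.* The trace of $U-\zeta$ at $y=0$ is $\xi^>=\sum_{|n|>1/\delta}\xi_ne^{inz}$. By (3.4) and (4.5), the function $U-\zeta-\xi^>-U[\tau]$ contributes $O(\delta^{1/2})$. For $\xi^>$, use (3.3) and $v_3\xi^>_z=Z(\xi^>v_3)-\xi^>Zv_3$:

$$\|B_{\xi^>}v\|_Y\lesssim_\varepsilon\sum_{|n|>1/\delta}|\xi_n|\big(\|lv\|_Y+|n|^{5/4}\|v\|_Y\big)\lesssim_\varepsilon\delta^{5/2}\delta^{-2}+\delta^{5/4}\delta^{-1}.$$

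*The change of variables.* Every analytic function $a$ of $\nabla\zeta$ that vanishes at $0$ satisfies $|\nabla^ja|_{\mathcal A}\lesssim\delta^{1/2-j}$. By (3.1), the pressure and viscous terms on the right of (4.4) are $O(\delta^{1/2})$. Also $J^{-1}D^{-1}$ is bounded on $Y$. The field $Dv$ satisfies the second estimate in (3.1), and $\|y\partial_\theta Dv\|_Y\lesssim1$.

*The transport terms.* In the norms of Lemma B.1, for $j=0,1$,

$$\|v\|_j+\|Dv\|_j\lesssim\delta^{-1-j},\qquad\|\tilde r\|_j+\|Dr-W_0e_3\|_j\lesssim\delta^{-1/2-j}.$$

The second bound follows from (4.5) and the Cauchy–Schwarz inequality in $s$. In addition, $\|l\hat v_2\|_{\ell^1L^1}\lesssim1$ and $\|\widehat{W_0'}\|_{L^1}\lesssim\delta^{-3/2}$.

Lemma B.1 bounds $(v\cdot\nabla(Dv))_{\neq}$ by $O_\varepsilon(\delta^{-13/4})$. It bounds $v\cdot\nabla(Dr)$ and $\tilde r\cdot\nabla(Dv)$ by $O_\varepsilon(\delta^{-11/4})$. With their prefactors, all three terms are $O_\varepsilon(\delta^{1/4})$.

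There remains $\nu W_0Zf$, where $f=Dv$. Write $W_0=\int\widehat{W_0'}(s')\,s'^{-1}\sin(s'y)\,ds'$. In each mode, the transform of $\sin(s'y)f$ has $L^1$ norm at most $(|s'|\,\|\hat f\|_{L^1}\|\partial_s\hat f\|_{L^1})^{1/2}$. Moreover,

$$\int|\widehat{W_0'}|\,|s'|^{-1/2}ds'\lesssim\|W_0'\|_{L^1}+\|W_0'\|_{H^{1/3}}\lesssim\delta^{-1/2}.$$

Using $m\lesssim\kappa^{5/4}+\varrho^{5/4}$, we conclude that

$$\nu\|W_0Zf\|_Y\lesssim\nu\delta^{-1/2}\big(\|\kappa^2f\|_Y^{1/2}+\delta^{-5/4}\|f\|_Y^{1/2}\big)\|y\partial_\theta f\|_Y^{1/2}\lesssim\delta^{3/4}.\qquad∎$$

### 4.4. Proof of Theorem 4.1

Let $\eta_*=(8\sqrt2/9)^{1/2}$ and $\rho_*=16\eta_*\cos z$. We introduce an even function $\rho(z)$ of zero mean, and an amplitude $A_l$ for each long mode. They range over the complex ball

$$\|\rho-\rho_*\|+|A_1-A_*|+\sum_{l\ge2}|A_l|<c_1,$$

where $c_1$ is small and independent of $\varepsilon$ and $\delta$. Apply Proposition 3.3 to $U=U[\varepsilon^{1/2}\rho]$.

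*Step 1: the wave.* By Lemma 4.3 and Cauchy's estimates, the equation

$$v=i\sum_lA_l\psi^l+(I-RB_U)^{-1}RN(v)$$

is solved by contraction. Its solution is holomorphic in the parameters and equals $i\sum A_l\psi^l+O_\varepsilon(\delta^{1/4})$. Apply $L-B_U$ to this equation. By Lemma 3.1, (4.6) is locally equivalent to

$$
\varepsilon^{1/2}\rho=\tilde\tau(v,v),\qquad A_l\,d_l(U)=O_\varepsilon(\delta^{1/4})\quad\text{for each long mode}, \tag{4.7}
$$

with holomorphic right-hand sides.

*Step 2: the higher harmonics.* We claim that $|d_l|\ge\varepsilon^2$ on the ball for all $l\ge2$. For $l$ beyond a fixed $l_0$, this follows from Proposition 3.3(b). For $2\le l\le l_0$, part (c) gives $\varepsilon^{-2}d_l=-4\sqrt2(l-1)+o(1)$ at $\rho_*$. Part (b) and Cauchy's estimates then prove the claim if $c_1$ is small. We can therefore solve for $A_l=O_\varepsilon(\delta^{1/4})$, $l\ge2$, by contraction.

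*Step 3: the remaining equations.* By Proposition 3.3(a) and Lemma 4.2(a),

$$\varepsilon^{-1/2}\tilde\tau(v,v)=A_1^2\mathcal M\rho+o(1),$$

where $\mathcal M$ is diagonal in the basis $\cos nz$. By (3.2), its entries are $O(n^{-3/4})$, uniformly in $\varepsilon$ and $\delta$. By Lemma 3.2, the $n$-th entry tends to $13T/(48n)$. Thus $\mathcal M$ converges in operator norm.

The first equation in (4.7) becomes

$$
\Big\{\Big(1-\frac{A_1^2}{|n|A_*^2}\Big)\rho_n\Big\}_{n\neq0}+o(1)=0, \tag{4.8}
$$

with the error small in $\|\cdot\|$, uniformly on the ball. Divide the equation for $l=1$ by $\varepsilon^2A_1$. It is then given by a uniformly bounded holomorphic function. On the line $\rho=16\eta\cos z$ it reads

$$
-4\sqrt2+\tfrac92\eta^2+o(1)=0. \tag{4.9}
$$

At $(\rho_*,A_*)$ both equations hold up to $o(1)$. By Cauchy's estimates, the second derivatives are bounded, and the first derivative is triangular up to $o(1)$:

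- the modes $|n|\ge2$ of (4.8) determine $\rho_n$, with coefficient $1-1/|n|$;
- the mode $n=1$ of (4.8) determines $A_1$, because $\eta_*\ne0$;
- equation (4.9) then determines $\eta$, with coefficient $9\eta_*$.

The derivative is thus uniformly invertible. For small $\varepsilon$, and then small $\delta$, the inverse function theorem gives a unique nearby zero, and this zero is nondegenerate. The construction commutes with complex conjugation, so the zero is real.

Formula (4.1) now defines a bounded, odd, localized solution of (2.1). It contains the stated modes, because $A_1\neq0$, $\rho_1\neq0$ and $\zeta=O(\delta^{1/2})$.

*Step 4: nondegeneracy.* Each elimination above has an invertible derivative. Hence the linearization of (4.2)–(4.4) in $(M,v)$ is injective.

Let $w$ be an odd localized solution of the linearization of (2.1), and let $U^{\rm ph}=\langle u_1\rangle$ in physical coordinates. We express $w$ as a variation of (4.1). Since $U=U^{\rm ph}(y-\zeta,z)$, the variation $\dot\xi$ of $\zeta(0,\cdot)$ must satisfy

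$$\dot\xi+\Pi\big(\partial_{x_2}U^{\rm ph}\,\dot\xi\big)=\Pi\langle w_1\rangle\quad\text{on }y=0,$$

where $\Pi$ projects onto $0<|n|\le1/\delta$. This equation is uniquely solvable, because $\partial_{x_2}U^{\rm ph}$ is small. Then (4.1) determines $(\dot M,\dot v)$.

The functions $\zeta$ and $\dot\zeta$ are Schwartz functions, so Lemma B.2 shows that $(\dot M,\dot v)$ lies in our spaces. It solves the linearized system. Hence it vanishes, and so does $w$. ∎

## 5. Steady states between walls

### 5.1. Persistence with distant walls

Fix $\varepsilon$ and $\delta$ as in Theorem 4.1, and return to the unscaled velocity components. Let $u^*$ be the resulting perturbation of $ye_1$. For parameters $(\alpha,\beta,\mu)$, we now set $\theta=\alpha x+\beta z$ and $\nabla=(\alpha\partial_\theta,\partial_y,\partial_z+\beta\partial_\theta)$. On $\mathbb T\times(-h,h)\times\mathbb T$, consider

$$
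(ye_1+u)\cdot\nabla u+u_2e_1+\nabla p=\mu\Delta u,\qquad\nabla\cdot u=0,\qquad u|_{y=\pm h}=0. \tag{5.1}
$$

**Proposition 5.1.** *For $(\alpha,\beta,\mu,1/h)$ close to $(\varepsilon,\varepsilon,\varepsilon\nu,0)$, problem (5.1) has a smooth odd solution. Its gradient tends to $\nabla u^*$ in $L^2$ as the parameters tend to that point.*

*Proof.* It suffices to argue along an arbitrary sequence of parameters, indexed by $j$.

*Step 1: formulation.* Write $u=\bar u(y)+v$, where $v$ has zero horizontal mean. The averaged equation gives $\bar u=\Gamma_j(v,v)$, where

$$\Gamma_j(v,w)=\mu^{-1}\int_0^y\Big(f-\frac1{2h}\int_{-h}^hf\Big),\qquad f=\overline{v_2\,(w_1,0,w_3)} .$$

For $u^*$ the same formula holds without the subtracted constant. We have

$$\|\Gamma_j(v,w)\|_{L^\infty}+\|\Gamma_j(v,w)'\|_{L^1}\le C\|v\|_{L^2}\|w\|_{L^2}.$$

Let $\mathcal E_j$ be the space of odd, divergence-free $H_0^1$ fields of zero horizontal mean, extended by zero. Then (5.1) becomes an equation $\mathcal F_j(v)=0$ in $\mathcal E_j^*$. The map $\mathcal F_j$ is a cubic polynomial, and its quadratic and cubic parts are bounded uniformly in $j$. Its derivative is a compact perturbation of the Stokes operator.

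Let $v^*=u^*-\bar u^*$ and $\Psi=\operatorname{curl}(-\Delta)^{-1}v^*$. Let $\chi_1\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$. Put

$$v^j=\operatorname{curl}_j\big(\chi_1(y/h_j)\Psi\big)\in\mathcal E_j.$$

By Lemma B.2, $v^j\to v^*$ in $H^1$ and $y\partial_\theta v^j\to y\partial_\theta v^*$ in $L^2$. The functions $\bar u^j=\Gamma_j(v^j,v^j)$ are uniformly bounded and converge locally uniformly to $\bar u^*$. Their derivatives converge in $L^1+L^\infty$. Hence $\mathcal F_j(v^j)\to0$.

By the inverse function theorem, it remains to bound $D\mathcal F_j(v^j)$ from below, uniformly for large $j$.

*Step 2: the lower bound.* Suppose that $\|w^j\|_{H^1}=1$ and $D\mathcal F_j(v^j)w^j\to0$. Any weak limit, completed by its mean part, is an odd localized solution of the linearized equation at $u^*$. By Theorem 4.1, $w^j\rightharpoonup0$.

By local compactness, all terms with a decaying coefficient tend to zero. Therefore

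$$
(ye_1+\bar u^j)\cdot\nabla w^j+w^j_2e_1-\mu\Delta w^j\to0\quad\text{in }\mathcal E_j^*. \tag{5.2}
$$

This operator preserves horizontal Fourier modes, and its transport part is skew. Testing with $\langle(0,w_2^j,w_3^j)\rangle$, and then with $\langle w_1^j\rangle e_1$, gives $\langle w^j\rangle\to0$ in $H^1$.

Next let $w$ be one fixed mode of $w^j$ with $l\neq0$, and let $\mathbf k$ be its horizontal wave vector. For large $\Lambda$, put $\omega(y)=(1-\chi_1(y/\Lambda))/y$. The field

$$\omega w+i\omega'w_2\,\mathbf k/|\mathbf k|^2$$

is divergence free and vanishes on the walls. Its $H^1$ norm is $O(1/\Lambda)$. Its product with $y$ is $(1-\chi_1(y/\Lambda))w+O(1/\Lambda)$ in $L^2$. Testing (5.2) with its conjugate gives $\int_{|y|>\Lambda}|w|^2=O(1/\Lambda)$, uniformly in $j$. So each such mode tends to zero in $L^2$.

High modes are uniformly small in $L^2$, by the $H^1$ bound. Hence $w^j\to0$ in $L^2$. Testing (5.2) with $w^j$ now gives $w^j\to0$ in $H^1$, a contradiction.

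We obtain a solution with $v-v^j\to0$ in $H^1$. It is smooth by elliptic regularity. The formula for $\Gamma_j$ gives the convergence of $\bar u'$ in $L^2$. ∎

### 5.2. Proof of Theorem 2.1

Let $u$ be given by Proposition 5.1, regarded as a function of $(x,y,z)$. Then

$$ye_1+h^{-1}u(hx,hy,hz)$$

solves (1.1) with $\mathrm{Re}=h^2/\mu$, provided that $h\alpha\in\frac{2\pi}{L_1}\mathbb Z$ and $h,\,h\beta\in\frac{2\pi}{L_3}\mathbb Z$.

Fix a small neighborhood of $(\varepsilon,\varepsilon,\varepsilon\nu)$. For large $\mathrm{Re}$, at least $c\,\mathrm{Re}^{3/2}$ such triples $(h,\alpha,\beta)$ have $(\alpha,\beta,h^2/\mathrm{Re})$ in this neighborhood. The Dirichlet integral of the perturbation is comparable to $1/h$, hence to $\mathrm{Re}^{-1/2}$.

The modes listed in Theorem 4.1 persist, so the spectrum of the solution determines the triple. Indeed, $h\alpha$ is the least positive streamwise frequency, and $h$ is the least positive spanwise frequency of the streamwise average. The spanwise frequencies that accompany $h\alpha$ lie in $h\beta+h\mathbb Z$, which determines $\beta$. Different triples therefore give solutions that are not translates of each other. ∎

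## Appendix A. A drift–diffusion system with small diffusivity

We prove Lemma 3.1. Fix a mode with $l\ge1$ and put $H=l\partial_s+\nu K^2$. The system $Lv=f$ reads

$$H\hat v_1=\hat f_1-\hat v_2-i\varepsilon^2l\hat p,\qquad H\hat v_2=\hat f_2+is\hat p,\qquad H\hat v_3=\hat f_3-i\gamma\hat p,\qquad l\hat v_1+\gamma\hat v_3=s\hat v_2 .$$

It implies

$$
H(K^2\hat v_2)=k^2\hat f_2+s(l\hat f_1+\gamma\hat f_3),\qquad iK^2\hat p=l\hat f_1-s\hat f_2+\gamma\hat f_3-2l\hat v_2 . \tag{A.1}
$$

The operator $H$ has no tempered kernel, so $L$ is injective. For the same reason, (A.1) and the equations for $\hat v_1,\hat v_3$ imply the full system. The inverse of $H$ is

$$H^{-1}a(s)=\frac1l\int_{-\infty}^sE(s,s')\,a(s')\,ds',\qquad E(s,s')=\exp\Big(-\varrho^{-3}\int_{s'}^sK^2\Big).$$

If $\varphi=H^{-1}a$, then $l\partial_s|\varphi|+\nu K^2|\varphi|\le|a|$. Multiply by the nonincreasing weight $m$ and integrate. Arguing also as for (3.1), we get

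$$
\int m\big(l|\partial_s\varphi|+\nu K^2|\varphi|+\delta|\varphi|\big)\,ds\lesssim\int m|a|\,ds . \tag{A.2}
$$

Suppose the mode is fixed, $a$ is bounded and tight in $L^1(m\,ds)$, and $\int a\to a_\infty$. Then

$$
\int m\,(\delta+\nu K^2)\,|lH^{-1}a-a_\infty E_l|\,ds\to0. \tag{A.3}
$$

Indeed, by (A.2) we may assume that $a$ has fixed compact support. We then put $s=t/\delta$ and use dominated convergence.

*Modes with $k\ge1/2$.* Here $R=L^{-1}$ and $k\approx\kappa$. The right-hand side of the first equation in (A.1) is $O(\kappa KF)$. Thus $\|v_2e_1\|_Y\lesssim\|f\|_Y$ follows from

$$
K(s')\int_{s'}^\infty m(s)E(s,s')K(s)^{-2}\,ds\lesssim m(s'). \tag{A.4}
$$

For $s'\ge-\kappa$, this holds because $m$ is monotone and $\int_{s'}^\infty K^{-2}\lesssim1/K(s')$. For $s'<-\kappa$, the range $s<s'/2$ is handled in the same way. On the range $s>s'/2$,

$$K(s')E(s,s')\lesssim|s'|e^{-c|s'/\varrho|^3}\lesssim s'_*,\qquad\int_{s'}^\infty mK^{-2}\,ds\lesssim(\kappa+s'_*)^{1/4}.$$

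This proves (A.4). Now (A.1) gives $K|\hat p|\lesssim F+l|\hat v_2|/\kappa$, which bounds $\|\nabla^\varepsilon p\|_Y$. Applying (A.2) to each component gives $\|v\|_X\lesssim\|f\|_Y$.

*Long modes.* Choose $\ell_l(f)$ so that the solution with force $f-\ell_l(f)b^le_1$ has $\hat v_2(0)=0$, and call this solution $Rf$. By (A.1), $l|\ell_l(f)|\lesssim\|f\|_Y$. So the modified force has norm $O(\|f\|_Y)$, and it agrees with $f$ on $(-1,1)$.

For $s<-1$ we argue as in (A.4). For $s>-1$ we integrate from $0$, which gives $lK^2|\hat v_2(s)|\lesssim|\int_0^sKF|$. In particular,

$$\int_{-1}^1l|\hat v_2|K^{-1}ds\lesssim\int_{-1}^1FK^{-1}ds.$$

Now $K|\hat p|\lesssim F+(F+l|\hat v_2|)/K$. By (A.2),

$$\|Rf\|_X\lesssim\|f\|_Y+\int_{-1}^1FK^{-1}\,ds .$$

Part (a) follows from $K\ge\varepsilon$ and $\|K^{-1}\|_{L^{4/3}}\lesssim\varepsilon^{-1/4}$.

*The waves $\phi^l$.* By (A.1),

$$\hat\phi^l_2=-\frac{4k\varepsilon}{K^2}\int_{-\infty}^sE(s,s')\,s'\hat b(s')\,ds',\qquad\hat q^l=\frac{4k^3}{K^4}\int_{-\infty}^sE(s,s')\,s'\hat b(s')\,ds'-\frac{2k^3\hat b}{K^2}.$$

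The integral is bounded and vanishes for $s<-2$. It tends to $1/(2\pi)$ locally uniformly on $s\ge-1$. Since $\int2k^3/(\pi K^4)\,ds=1$, we obtain the assertions on $q^l$ and $\phi_2^l$, and also $\|\nabla^\varepsilon p^l\|_Y\lesssim1$. The remaining assertions follow from (A.2) and (A.3). ∎

## Appendix B. Two auxiliary results

For an odd field $a$, and every $l\in\mathbb Z$, put $\lambda=\max(1,|l|)$ and

$$a^\sharp=\kappa^{1/4}\big(\lambda|\hat a_1|+\kappa|\hat a_2|+\kappa|\hat a_3|\big),\qquad\|a\|_j=\sum_{l,n}\int\lambda^{(2-j)/3}(1+K)^ja^\sharp\,ds .$$

**Lemma B.1.** *For odd fields $a$ and $f$,*

$$\|(a\cdot\nabla f)_{\neq}\|_Y\lesssim_\varepsilon\|a\|_1\|f\|_0+\|a\|_0\|f\|_1+\delta^{-5/4}\|a\|_0\|f\|_0+\delta^{-5/4}\|\lambda\hat a_2\|_{\ell^1L^1}\|f\|_1 .$$

*If $a$ is divergence free and independent of $\theta$, the last term may be replaced by $\delta^{-1/4}\|a\|_0(\|f\|_1+\|Kf\|_Y)$. If $f=W_0(y)e_3$, only the terms with $\|f\|_1$ occur, and that norm may be replaced by $\|\widehat{W_0'}\|_{L^1}$.*

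*Proof.* We mark frequencies of $a$ by one prime and frequencies of $f$ by two. Constants may depend on $\varepsilon$, so $\lambda\lesssim\kappa$. The symbol of $a\cdot\nabla$ is bounded by $|\hat a_1|\lambda''+|\hat a_2||s''|+|\hat a_3|\kappa''$. We use $m\lesssim\kappa^{5/4}+s_*^{5/4}$.

For the part $\kappa^{5/4}$, the output weight exceeds the weight in $f^\sharp$ by at most $C\kappa'^{1/4}(1+\kappa'/\lambda'')$. The integrand is therefore $O((1+K'+K'')a^\sharp f^\sharp)$. This gives the first two terms.

For the other part, $s_*^{5/4}\lesssim\delta^{-5/4}(\lambda'\lambda'')^{5/12}$. Since $\lambda\kappa''/\kappa\lesssim\kappa'\lambda''$, the horizontal derivatives contribute this factor times $a^\sharp f^\sharp$. The vertical derivative contributes it times $|\hat a_2|K''\lambda''^{-1/4}f^\sharp$. These give the last two terms.

If $a$ is independent of $\theta$ and divergence free, treat the vertical derivative instead with

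$$s_*^{5/4}\lesssim s_*''^{\,5/4}+\varrho^{1/4}|s'|,\qquad\kappa^{-1}\lesssim\kappa'/\kappa'',\qquad|s'\hat a_2|=|n'\hat a_3|.$$

If $f=W_0e_3$, only the vertical derivative is present. ∎

**Lemma B.2.** *Let $u$ be a bounded, odd, localized solution of (2.1), with horizontal mean $\bar u$, and let $v=u-\bar u$. Then $\bar u'\in L^1$. The functions $v$, $y\partial_\theta v$, $\bar u'$ and the suitably normalized pressure lie in $H^j$ for every $j$. The same holds for odd localized solutions of the linearization at $u$.*

*Proof.* Poincaré's inequality gives $v\in H^1$. The averaged equation gives $\nu\bar u_i'=\overline{v_2v_i}$ for $i=1,3$. There is no constant of integration, because $\bar u'\in L^2$. Also $\bar p=-\overline{v_2^2}$.

Suppose that $v\in H^j$. Then the quadratic terms $f$ in the equation for $v$ lie in $H^{j-1}$. So does $\nabla^\varepsilon p$, since $\Delta(p-\bar p)=\nabla\cdot f-2\partial_\theta v_2$. Test the equation with $(1-\Delta)^jv$, smoothly truncated in frequency. The commutator of this multiplier with $y\partial_\theta$ has order $2j$, uniformly in the truncation. Hence $v\in H^{j+1}$.

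The equation then gives the assertion on $y\partial_\theta v$. The linearized equation is treated in the same way. ∎
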